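\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,cite}
\usepackage[colorlinks=true,citecolor=black,linkcolor=blue]{hyperref}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Fi}{\mathrm{Fi}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Id}{\mathrm{I}_d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\kk}{\mathbf k}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inner}[2]{\langle#1,#2\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{The entropic CLT in high dimensions: sharp rates without convexity or spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove quantitative forms of the entropic central limit theorem (CLT) in $\RR^d$ which need neither log-concavity nor a Poincar\'e inequality, and whose constants do not depend on $d$. (a) Barron's theorem holds at the rate $\EE\norm{X}^4/n$ for every isotropic $X$ of finite entropy, with the optimal exponential dependence on the entropy. (b) The relative Fisher information satisfies a sharp Berry--Esseen inequality. (c) For summands of length about $\sqrt d$, we find the asymptotic value of the relative entropy, in terms of cumulants, as soon as $n$ exceeds $d$ by a polylogarithmic factor. This gives a necessary and sufficient condition for the high-dimensional CLT in entropy, total variation and transportation distance, and exact rates for sums of Gaussian tensor powers. The proofs rest on an expansion of the score with a dimension-free remainder.
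\end{abstract}

\section{Introduction}

Let $X$ be an isotropic random vector in $\RR^d$, let $X^{(1)},X^{(2)},\dots$ be independent copies of it, and set $S_n=\frac1{\sqrt n}\sum_{i=1}^nX^{(i)}$. Let $G$ be a standard Gaussian vector. Barron's theorem \cite{Barron} says that the relative entropy $\Ent(S_n\|G)$ tends to zero whenever $\Ent(X\|G)$ is finite. When $d$ grows with $n$, one wants to know how many summands this takes, and which features of $X$ decide the answer.

Eldan, Mikulincer and Zhai \cite{EMZ} proved the bound $Cd^{10}(1+\Ent(X\|G))/n$ for log-concave $X$. For general $X$ their method gives convergence without a rate. The log-concave case is now well understood, but the arguments depend on convexity or on a spectral gap. They do not cover, for example, a law with disconnected support or with polynomial tails. In this paper we treat the general case.

We measure the roughness of $X$ by the largest amount of relative entropy carried by a single direction:
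\[
D=D(X):=\sup_{\norm\theta=1}\Big(\Ent(X\|G)-\Ent(P_{\theta^\perp}X\|P_{\theta^\perp}G)\Big),
\]
where $P_{\theta^\perp}$ is the orthogonal projection onto $\theta^\perp$. By the chain rule, $0\le D\le\Ent(X\|G)\le dD$. Our first result makes Barron's theorem quantitative in every dimension.

\begin{theorem}\label{thm:ent}
Let $X$ be isotropic with $\Ent(X\|G)<\infty$. For a universal constant $C$ and every $n\ge1$,
\[
\Ent(S_n\|G)\le C(1+D)^2e^{2D}\,\frac{\EE\norm X^4}{n}.
\]
\end{theorem}

Next we consider a stronger distance. If $X$ has density $f$, its Fisher information matrix is $J(X)=\int(\nabla f)^{\otimes2}/f$, and for isotropic $X$ the relative Fisher information is $\Fi(X\|G)=\Tr J(X)-d$. Stam's entropy--Fisher information inequality, applied on lines, gives $e^{2D}\le\norm{J(X)}_{op}$. In particular $D$ can stay bounded when $\Ent(X\|G)$ is of order $d$.

\begin{theorem}\label{thm:fisher}
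Let $X$ be isotropic and suppose that $J=J(X)$ is finite. For a universal constant $C$ and every $n\ge1$,
\[
\Fi(S_n\|G)\le \frac{C\,\EE\big[\inner X{JX}^2\big]}{n},\qquad
\Ent(S_n\|G)\le\frac{C\,\EE\big[\norm X^2\inner X{JX}\big]}{n}.
\]
Both bounds also hold with $J=J(S_r)$, if this matrix is finite and $n\ge20r$.
\end{theorem}

\begin{remark}
The powers of $J$, and the exponent $2$ in $e^{2D}$, cannot be lowered. Take $d=1$, $X=\sqrt{1-\sigma^2}\,\xi+\sigma G$ with $\xi$ an independent random sign, and $n=\lceil\sigma^{-2}\rceil$ with $\sigma$ small. Then $e^{2D}\le J(X)\le\sigma^{-2}$. At $t=\pi\sqrt{n/(1-\sigma^2)}$ we have $|\EE e^{itS_n}|\ge c$. Hence $\Ent(S_n\|G)\ge c$ by Pinsker's inequality, and $J(S_n)\ge t^2|\EE e^{itS_n}|^2\ge c\sigma^{-2}$.
\end{remark}

When $\norm X$ is of order $\sqrt d$ and $D$ is bounded, Theorem \ref{thm:ent} shows that $n\gg d^2$ summands always suffice. Many laws need fewer. Our main result determines the distance to the Gaussian for each law separately. Let $\kappa_k(X)$ be the $k$-th cumulant tensor of $X$, with Hilbert--Schmidt norm $\norm{\kappa_k(X)}$, and put
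\[
\cE_m=\sum_{k=3}^m\frac{\norm{\kappa_k(X)}^2}{2\,k!\,n^{k-2}},\qquad
\cF_m=\sum_{k=3}^m\frac{\norm{\kappa_k(X)}^2}{(k-1)!\,n^{k-2}}.
\]

\begin{theorem}\label{thm:exact}
There is a universal constant $C_0$ with the following property. Let $m\ge2$ and let $X$ be isotropic with $\EE\norm X^{2m}<\infty$. Let $K$ and $r$ satisfy one of the conditions
\begin{enumerate}
\item[(a)] $r$ is a positive integer and $J(S_r)\preceq K\Id$;
\item[(b)] $\Ent(X\|G)<\infty$, $K=(1+D)e^{2D}$ and $r=K\ln n$.
\end{enumerate}
Set $n_*=r+\big(K^m\EE\norm X^{2m}\big)^{\frac1{m-1}}$ and $\varepsilon=m^{C_0}\sqrt{n_*/n}$. If $\varepsilon\le\frac12$, then
\begin{equation}\label{eq:exact}
\big|\Ent(S_n\|G)-\cE_m\big|\le\varepsilon\,\cE_m+\varepsilon^{2m-3},
\end{equation}
and the quadratic transportation distance satisfies $2^{-m}\cE_m\le\cW_2^2(S_n,G)\le2\,\Ent(S_n\|G)$. In case (a) we also have $|\Fi(S_n\|G)-\cF_m|\le\varepsilon\,\cF_m+\varepsilon^{2m-3}$.
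\end{theorem}

Suppose that $J(X)\preceq K\Id$ and $\norm X\le\beta$, and take $m$ of order $\ln(3Kd)$. Then $n_*\le CK\beta^2$, and the theorem applies once $n\ge CK\beta^2\ln^C(3Kd)$. For bounded $K$ and $\beta$ of order $\sqrt d$, this is $n\ge d\,\mathrm{polylog}(d)$. The entropy need not be small for \eqref{eq:exact} to hold. The theorem is also informative for discrete $X$, since $\sqrt{1-t}X+\sqrt tG$ satisfies (a) with $r=1$ and $K=1/t$. It then describes $S_n$ down to a resolution slightly larger than the length $\beta/\sqrt n$ of one step.

\begin{remark}
Let $X=(\xi+G)/\sqrt2$ with $\xi$ isotropic and independent of $G$, so that $J(X)\preceq2\Id$. If $\xi$ is uniform on the vertices of a regular simplex and $d\ge2$, then $\norm{\kappa_3(\xi)}^2=d(d-1)$, and \eqref{eq:exact} gives $\Ent(S_n\|G)\sim d(d-1)/(96n)$ as $n\to\infty$. Thus the rate $d^2/n$ in Theorems \ref{thm:ent} and \ref{thm:fisher} is optimal.

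The range of Theorem \ref{thm:exact} is optimal up to logarithms. Gauss quadrature and Carath\'eodory's theorem provide a vector $\xi$ with $\norm\xi\le C_m\sqrt d$ which takes at most $(d+1)^m$ values and has Gaussian moments up to order $m$. Then $\cE_m=0$, whereas $\Ent(S_n\|G)\ge\frac d2\ln2-nm\ln(d+1)$.
\end{remark}

As a consequence, finitely many cumulants decide whether the high-dimensional CLT holds.

\begin{theorem}\label{thm:criterion}
Fix $m\ge3$ and $\alpha>\frac1{m-1}$. For each $d$, let $X=X_d$ be isotropic in $\RR^d$ with finite relative entropy, and let $n=n_d\ge d^{1+\alpha}$. Suppose that $D(X)=o(\ln d)$ and $\EE\norm X^{2m}\le d^{m+o(1)}$. As $d\to\infty$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\Ent(S_n\|G)\to0$;
\item[(ii)] the total variation distance between $S_n$ and $G$ tends to $0$;
\item[(iii)] $\cW_2(S_n,G)\to0$;
\item[(iv)] $\norm{\kappa_k(X)}^2=o(n^{k-2})$ for every $3\le k\le m$.
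\end{enumerate}
\end{theorem}

For $m=3$, the last condition reads $\EE\inner{X^{(1)}}{X^{(2)}}^3=o(n)$. Finally, condition (a) allows $X$ to be singular, which we illustrate with tensor powers.

\begin{theorem}\label{thm:tensor}
Fix $q\ge2$ and $\alpha>0$. Let $g$ be a standard Gaussian vector in $\RR^p$ and let $X=(g_{a_1}\cdots g_{a_q})_{a_1<\dots<a_q}$. If $p\to\infty$ and $n\ge p^{q+\alpha}$, then
\[
\Ent(S_n\|G)\sim\frac{p^{3q/2}}{12\,((q/2)!)^3\,n}\quad(q\text{ even}),\qquad
\Ent(S_n\|G)\asymp\frac{p^{2q}}{n^2}\quad(q\text{ odd}).
\]
In both cases $\cW_2^2(S_n,G)$ has the same order. The implied constants depend only on $q$ and $\alpha$.
\end{theorem}

\subsection{An outline of the method}

Let $f$ be the density of an isotropic sum $S$, and let $\rho_k=(-1)^k\nabla^kf/f$ be its $k$-th score. For a Gaussian these are the Hermite tensors. The definition of cumulants leads to the formal identity
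\[
S-\rho_1=\sum_{k\ge2}\frac1{k!}\,\kappa_{k+1}(S)\rho_k,
\]
and the squared $L^2$ norm of the left side is $\Fi(S\|G)$. We show that the series can be truncated with a dimension-free error, and that its terms behave almost like orthogonal Hermite polynomials.

The difficulty is in the truncation. The usual Taylor remainder evaluates densities at points between two possible values of a summand. The sum may almost never visit such points, so dividing by $f$ is dangerous. We arrange the expansion so that every remainder involves only two actual values of a summand. A two-point estimate then controls it, using the fact that a convolution of several densities rarely has steep valleys. Finally, we use one half of the summands to smooth the other half. The remainders become conditionally independent, and Bessel's inequality adds them up with no loss in $d$.

\subsection{Related work}

In dimension one, the rate $1/n$ under a Poincar\'e inequality is due to Artstein, Ball, Barthe and Naor \cite{ABBN} and to Johnson and Barron \cite{JB}. Johnson \cite{Johnson} replaced this hypothesis by a condition on maximal correlation. In $\RR^d$, bounds under a Poincar\'e inequality were obtained by Courtade, Fathi and Pananjady \cite{CFP} and by Deng, Wang and Xu \cite{DWX}. For log-concave vectors, Maitre \cite{Maitre} improved the bound of \cite{EMZ}, reaching the order $d/n$. We do not improve on the log-concave results. The simplex example shows that their dependence on $d$ fails for general laws.

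The closest predecessors of our theorems are the works of Bobkov, Chistyakov and G\"otze. In \cite{BCGbe} they proved the one-dimensional case of Theorem \ref{thm:ent}, with a larger dependence on $D$. In \cite{BCGedge,BCGfisher} they found asymptotic expansions of the entropy and of the Fisher information for a fixed law as $n\to\infty$. The error terms there depend on the law, and on the dimension, in an unspecified way. As far as we know, Theorem \ref{thm:fisher} and the exponent in Theorem \ref{thm:ent} are new even for $d=1$.

Fourth-moment bounds in weaker metrics have advanced recently. For $\cW_2$, Bonis \cite{Bonis} and Fang, Su, Wang and Wang \cite{FSWW} removed the logarithm from the bound in \cite{EMZ}. For convex sets, see Zhilova \cite{Zhilova}. Our use of Bessel's inequality is similar to that in \cite{FSWW}.

For $q=2$, Theorem \ref{thm:tensor} concerns Wishart matrices, where the threshold $n\asymp p^3$ is known \cite{BDER,JL,BG}. For general $q$, Mikulincer \cite{Mik} proved convergence when $n\gg p^{2q-1}$, for a wider class of vectors $g$. Theorem \ref{thm:tensor} lowers this exponent in the Gaussian case for every $q\ge3$. Statistical and computational forms of the CLT for tensors are also studied by De and Kunisky \cite{DK}.

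Several ingredients are borrowed. Cumulant expansions of Stein's identity for smooth test functions go back to Barbour \cite{Barbour}. Lemma \ref{lem:moments} is a directional version of a theorem of Bobkov \cite{Bobkov}. Lemma \ref{lem:uniform} combines an estimate in the spirit of \cite{BCGchar} with the entropy increments of Kaimanovich and Vershik \cite{KV}. The diagram formula for Appell polynomials is classical \cite{GS}.

\subsection{Notation}

A random vector is isotropic if it is centered with covariance $\Id$. We write $\norm\cdot$ for the Euclidean norm of a vector or tensor, and $\kappa_{k+1}T$ for the vector obtained by contracting $\kappa_{k+1}$ with a $k$-tensor $T$. Cumulants are defined by the formal series $\psi(z)=\ln\EE e^{\inner zX}=\sum_k\inner{\kappa_k(X)}{z^{\otimes k}}/k!$, used only up to the order of the available moments. Differential entropy is $h(\cdot)$ and mutual information is $I(\cdot\,;\cdot)$. The vectors $Z,Z^{(i)}$ are standard Gaussians independent of everything else. The letters $C,c$ denote positive universal constants that can change from line to line.

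\section{Obtaining convergence rates from an expansion of the score}

For a random vector $N$ with density $f$, let $\rho_k(N)=(-1)^k(\nabla^kf/f)(N)$ and $\rho(N)=\rho_1(N)$. The score $\rho(N)$ is centered with covariance $J(N)$, and $\EE[\nabla^k\varphi(N)]=\EE[\varphi(N)\rho_k(N)]$ for test functions $\varphi$. If $N=N_1+\dots+N_k+N'$ with independent terms, and $N_1,\dots,N_k$ have integrable scores, then integrating by parts once in each $N_j$ gives
\begin{equation}\label{eq:product}
\rho_k(N)=\EE\big[\rho(N_1)\otimes\dots\otimes\rho(N_k)\,\big|\,N\big].
\end{equation}
For isotropic $S$ we have $J(S)-\Id=\mathrm{Cov}(S-\rho(S))$, and so $\Fi(S\|G)=\EE\norm{S-\rho(S)}^2$.

Let $b$ be a norm on $\RR^d$ with $b(v)\ge\norm v$. We call $N$ \emph{$b$-regular} if it has a density $f$ such that, for every $v$, the derivative $\partial_vf$ is a measure of total variation at most $b(v)$. This holds if $\inner v{J(N)v}\le b(v)^2$ for all $v$. The main bound of this section does not require identical distributions.

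\begin{theorem}\label{thm:expansion}
Let $m\ge2$ and let $S=\sum_i\xi_i$ be an isotropic finite sum of independent centered vectors with finite moments of order $2m$. Suppose that the summands can be divided into $10m$ classes, each with a $b$-regular sum. Then
\[
\EE\Big\lVert S-\rho(S)-\sum_{k=2}^{m-1}\frac{\kappa_{k+1}(S)\rho_k(S)}{k!}\Big\rVert^2\le C^m\sum_i\EE\big[b(\xi_i)^{2m}\big],
\]
where Gaussian summands may be omitted from the right side.
\end{theorem}

The proof uses two lemmas.

\subsection{Moments of the score and a two-point estimate}

\begin{lemma}\label{lem:moments}
Let $P\ge2$ be an integer. If $N$ is a sum of independent vectors, $P+1$ of which are $b$-regular, then $\EE|\inner{\rho(N)}v|^P\le(3b(v))^P$ for every $v$.
\end{lemma}

\begin{proof}
Let $N_j$ be one of the regular summands. Restrict its density to lines parallel to $v$, and decompose each restriction into level sets. Almost every level set is a finite union of intervals. Thus $N_j$ has the law of $V_j+\ell_jU_jv$, where $U_j$ is uniform on $[0,1]$ and independent of $(V_j,\ell_j)$. An interval of length $\ell$ contributes $\ell$ to the mass and $2$ to the variation, so the coarea formula gives $\EE[2/\ell_j]\le b(v)$.

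Condition on all the pairs $(V_j,\ell_j)$, and let $g$ be the density of $W=\sum_{j=1}^{P+1}\ell_jU_j$. By Brunn's theorem, $g^{1/P}$ is concave on $[0,\sum_j\ell_j]$. It is symmetric about the midpoint, and $g(x)=x^P/(P!\prod_j\ell_j)$ for small $x>0$. Hence $|(g^{1/P})'|^P\le1/(P!\prod_j\ell_j)$, and
\[
\int|g'/g|^Pg=P^P\int|(g^{1/P})'|^P\le e^P\sum_{j=1}^{P+1}\prod_{l\ne j}\frac1{\ell_l}.
\]
The expectation of the right side is at most $e^P(P+1)(b(v)/2)^P\le(3b(v))^P$. Integration by parts in $W$ shows that $\inner{\rho(N)}v=-\EE[(g'/g)(W)|N]$, and Jensen's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:taylor}
Let $f$ be the density of a sum of $5m$ independent $b$-regular vectors. Let $0\le a<m$, and let $v,v_1,\dots,v_a$ have $b$-norm at most $B/3$. Put $u=\partial_{v_1}\cdots\partial_{v_a}f$ and
\[
R(x)=u(x+v)-\sum_{k=0}^{m-a-1}\frac{\partial_v^ku(x)}{k!}.
\]
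Then, with the convention $0/0=0$,
\[
\int\frac{R(x)^2}{f(x)+f(x+v)}\,dx\le Cm^2\min(B^{2m},B^{2m-2}).
\]
\end{lemma}

\begin{proof}
Let $w$ be a derivative of $f$ of order $k\le m$ along the given directions. Apply \eqref{eq:product} to $k$ groups of five summands, and Lemma \ref{lem:moments} with $P=4$. This shows that $w$ vanishes almost everywhere on $\{f=0\}$ and that
\begin{equation}\label{eq:w}
\int w^2/f\le\Big(\int w^4/f^3\Big)^{1/2}\le B^{2k}.
\end{equation}
Write $Q(x)=f(x)+f(x+v)$. The function $R$ is a combination, with coefficients bounded by $1$, of at most $m+1$ such derivatives of order less than $m$, evaluated at $x$ or $x+v$. This settles the case $B\ge1$.

Assume that $B<1$, and let $E=\{x:\int_0^1f(x+sv)ds>eQ(x)\}$. Outside $E$, Taylor's formula and the Cauchy--Schwarz inequality give, with $w=\partial_v^{m-a}u$,
\[
R(x)^2\le\Big(\int_0^1|w(x+sv)|ds\Big)^2\le eQ(x)\int_0^1\frac{w^2}{f}(x+sv)\,ds.
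\]
So $\int_{E^c}R^2/Q\le eB^{2m}$.

Now let $P=4m$. For $x\in E$, the function $s\mapsto f(x+sv)^{1/P}$ starts at a value at most $Q(x)^{1/P}$ and exceeds $(eQ(x))^{1/P}$ somewhere in $[0,1]$. By Lemma \ref{lem:moments} it is absolutely continuous for almost every $x$. Since $e^{1/P}-1\ge1/P$,
\[
Q(x)\le\Big(P\int_0^1|\partial_vf^{1/P}|(x+sv)ds\Big)^P\le\int_0^1\big(|\partial_vf/f|^Pf\big)(x+sv)\,ds .
\]
Lemma \ref{lem:moments} therefore gives $\int_EQ\le B^{4m}$. Each term $w$ of $R$, evaluated at $x$ or at $x+v$, now satisfies
\[
\int_Ew^2/Q\le\Big(\int w^4/f^3\Big)^{1/2}\Big(\int_EQ\Big)^{1/2}\le B^{2m}
\]
by \eqref{eq:w}. Thus $\int_ER^2/Q\le(m+1)^2B^{2m}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:expansion}}

Let $F:\RR^d\to\RR^d$ be smooth and compactly supported, and set
\[
e_i=\EE\inner{\xi_i}{F(S)}-\sum_{k=1}^{m-1}\frac1{k!}\inner{\kappa_{k+1}(\xi_i)}{\EE\nabla^kF(S)}.
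\]
Cumulants are additive and $\kappa_2(S)=\Id$. By duality, it is enough to bound $|\sum_ie_i|^2$ by $C^m\EE\norm{F(S)}^2\sum_i\EE b(\xi_i)^{2m}$. If $\xi_i$ is Gaussian then $e_i=0$, so we leave such indices out of the error sums below. Let $\mathcal A$ be the union of $5m$ of the classes. It suffices to bound $\sum_{i\in\mathcal A}e_i$, since the complement is handled in the same way. Let $N=\sum_{i\notin\mathcal A}\xi_i$, and let $f$ be its density.

Fix $i\in\mathcal A$ and let $\xi^0_i,\dots,\xi^m_i$ be independent copies of $\xi_i$, independent of all other variables. We drop the index $i$ for the moment. Put $f_l=f(\cdot-\xi^l)$ and $v_l=\xi^l-\xi^{l-1}$, so that $f_{l-1}=f_l(\cdot+v_l)$. Consider the $2^{m-1}$ sequences $\kk=(k_1,\dots,k_j)$ of positive integers with sum $|\kk|<m$, including the empty one. We always write $j$ for the length of $\kk$. Define
\[
\partial^\kk=\prod_{l=1}^j\frac{\partial_{v_l}^{k_l}}{k_l!},\qquad
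R_\kk=\partial^\kk f_j-\partial^\kk f_{j+1}-\sum_{k=1}^{m-|\kk|-1}\partial^{(\kk,k)}f_{j+1}.
\]
Up to a translation and a factor at most $1$, this is a remainder of the form in Lemma \ref{lem:taylor}, with $v=v_{j+1}$. Summing over $\kk$, the terms telescope to
\[
f_0=\sum_\kk\partial^\kk f_{j+1}+\sum_\kk R_\kk .
\]
Multiply by $\xi^0$ and take expectations. Since $\xi^{j+1}$ is independent of $\xi^0$ and $\partial^\kk$,
\begin{equation}\label{eq:onestep}
\EE[\xi^0f_0]=\mathcal L\,\EE[f_0]+\sum_\kk\EE[\xi^0R_\kk],\qquad\mathcal L:=\sum_\kk\EE[\xi^0\partial^\kk].
\end{equation}

We claim that $\mathcal L=\sum_{k=1}^{m-1}\kappa_{k+1}(\xi)(-\nabla)^k/k!$. Identity \eqref{eq:onestep} is algebraic, so it also holds when $f$ is a polynomial of degree less than $m$, in which case every $R_\kk$ vanishes. The claimed operator satisfies the same identity on these polynomials, as one sees by substituting $z=-\nabla$ in $\EE[\xi e^{\inner z\xi}]=\nabla\psi(z)\,\EE e^{\inner z\xi}$. The map $f\mapsto\EE f(\cdot-\xi)$ is a bijection of this space of polynomials, and both operators have order less than $m$. The claim follows.

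Return to the density $f$. For $l\in\{j,j+1\}$ define
\[
\omega_i^{\kk,l}=\frac{R_\kk}{f_j+f_{j+1}}(N+\xi_i^l),\qquad S^l=N+\sum_{i\in\mathcal A}\xi_i^l .
\]
The vector $S^l$ has the law of $S$. Given the copies of $\xi_i$, the vector $N+\xi_i^l$ has density $f_l$. Integrating \eqref{eq:onestep} against $x\mapsto\EE F(x+S-N-\xi_i)$ and summing over $i$, we obtain
\begin{equation}\label{eq:sum}
\sum_{i\in\mathcal A}e_i=\sum_\kk\sum_{l\in\{j,j+1\}}\EE\Big\langle\sum_{i\in\mathcal A}\omega_i^{\kk,l}\xi_i^0,\;F(S^l)\Big\rangle .
\end{equation}

Fix $\kk$ and $l$, and write $\omega_i=\omega_i^{\kk,l}$ and $B_i=6\max_{0\le a\le m}b(\xi_i^a)$. By Lemma \ref{lem:taylor},
\[
\EE[\omega_i^2\,|\,\xi_i^0,\dots,\xi_i^m]\le Cm^2\min(B_i^{2m},B_i^{2m-2}).
\]
Given $N$, the vectors $\omega_i\xi_i^0$ are independent. Moreover, $\sum_i\EE[\inner\theta{\xi_i^0}^2|N]\le1$ for every unit vector $\theta$. The Cauchy--Schwarz inequality therefore gives $\norm{\sum_i\EE[\omega_i\xi_i^0|N]}^2\le\sum_i\EE[\omega_i^2|N]$. Separating the conditional variance from the conditional mean, and using $\norm{\xi_i^0}\le B_i$, we get
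\[
\EE\Big\lVert\sum_i\omega_i\xi_i^0\Big\rVert^2\le\sum_i\EE\big[(\norm{\xi_i^0}^2+1)\omega_i^2\big]\le Cm^2\sum_i\EE B_i^{2m}\le C^m\sum_i\EE b(\xi_i)^{2m}.
\]
There are $2^m$ pairs $(\kk,l)$ in \eqref{eq:sum}, so one more application of Cauchy--Schwarz completes the proof.\qed

\subsection{Identically distributed summands}

For $0\le s\le1$ let
\[
Y_s=\frac1{\sqrt n}\sum_{i=1}^n\big(\sqrt s\,X^{(i)}+\sqrt{1-s}\,Z^{(i)}\big).
\]
This vector is isotropic, $Y_1=S_n$, and $\kappa_k(Y_s)=s^{k/2}n^{1-k/2}\kappa_k(X)$ for $k\ge3$. De Bruijn's identity reads
\begin{equation}\label{eq:debruijn}
\Ent(Y_a\|G)=\int_0^a\Fi(Y_s\|G)\,\frac{ds}{2s},\qquad0<a\le1 .
\end{equation}
By a \emph{block of size $a$} we mean the part of the sum $Y_s$ corresponding to $a$ of the indices. Suppose that $J(S_r)\preceq J$, and put $J_s=(sJ^{-1}+(1-s)\Id)^{-1}$, so that $\Id\preceq J_s\preceq J$. We use the matrix form of Stam's inequality: $J(N+N')^{-1}\succeq J(N)^{-1}+J(N')^{-1}$ for independent $N,N'$. Adding an independent vector never increases $J$. Thus a block $N$ of size $a\ge r$ satisfies
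\begin{equation}\label{eq:block}
J(N)\preceq\frac{n}{r\lfloor a/r\rfloor}J_s\preceq\frac{2n}aJ_s .
\end{equation}
If $n\ge10mr$, we can divide $Y_s$ into $10m$ blocks of size at least $\max(r,n/(20m))$. Theorem \ref{thm:expansion}, with $b(v)^2=40m\inner v{J_sv}$, gives
\begin{equation}\label{eq:iid}
\EE\Big\lVert Y_s-\rho(Y_s)-\sum_{k=2}^{m-1}\frac{\kappa_{k+1}(Y_s)\rho_k(Y_s)}{k!}\Big\rVert^2\le\frac{(Cms)^m}{n^{m-1}}\,\EE\big[\inner X{J_sX}^m\big].
\end{equation}

\section{Convergence rates under a fourth moment}

In this section we may assume that $\EE\norm X^4<\infty$.

\subsection{The case of finite Fisher information: proof of Theorem \ref{thm:fisher}}

Let $n\ge20r$. For $m=2$, inequality \eqref{eq:iid} says that $\Fi(Y_s\|G)\le Cs^2\,\EE[\inner X{J_sX}^2]/n$. The choice $s=1$ gives the first bound. For the second, note that $\inner X{J_sX}^2\le\norm X^2\inner X{J_s^2X}$ and $\int_0^1J_s^2\,ds=J$, and apply \eqref{eq:debruijn}.

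It remains to consider $r=1$ and $n<20$. The logarithmic Sobolev inequality and Stam's inequality give $2\Ent(S_n\|G)\le\Fi(S_n\|G)\le\Tr J$. In an eigenbasis of $J$,
\[
\Tr J\le\sum_aJ_{aa}\EE X_a^4\le\EE\big[\norm X^2\inner X{JX}\big]\le\EE\big[\inner X{JX}^2\big].
\]
This proves the theorem.\qed

\subsection{The case of finite entropy: proof of Theorem \ref{thm:ent}}

Finite entropy does not force any $J(S_r)$ to be finite. It does produce a smooth component in every direction, and this will be enough.

\begin{lemma}\label{lem:uniform}
There is a positive integer $\ell\le C(1+D)e^{2D}$ such that, for every unit vector $\theta$, the sum $X^{(1)}+\dots+X^{(\ell)}$ has the law of $N+\eta U\theta$. Here $\eta\in\{0,1\}$, $\PP(\eta=1)\ge\frac1{64}$, and $U$ is uniform on $[0,1]$ and independent of $(N,\eta)$.
\end{lemma}

\begin{proof}
Write $W=\inner X\theta$ and $V=P_{\theta^\perp}X$. By the definition of $D$, we have $h(W|V)\ge\frac12\ln(2\pi e)-D$. We first show that
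\begin{equation}\label{eq:char}
\gamma(t):=\EE\big[1-|\EE[e^{itW}|V]|^2\big]\ge ce^{-2D}\min(t^2,1).
\end{equation}
Let $a(V)\in[-\pi,\pi)$ be an argument of $\EE[e^{itW}|V]$. Write $tW-a(V)=2\pi M+\phi$, with $M$ an integer and $\phi\in[-\pi,\pi)$. Then $\EE\phi^2\le C\,\EE[1-\cos\phi]\le C\gamma(t)$ and $\EE M^2\le C(1+t^2)$. Denote the Shannon entropy of $M$ by $H(M)$. Bounding entropies by second moments,
\[
h(W|V)+\ln|t|\le H(M)+h(\phi)\le\tfrac12\ln\big(C(1+t^2)\gamma(t)\big),
\]
which implies \eqref{eq:char}.

Let $(W_i,V_i)$ correspond to $X^{(i)}$, let $\mathbf V=(V_i)_{i\ge1}$, and let $f_k$ be the conditional density of $\Sigma_k=W_1+\dots+W_k$ given $\mathbf V$. Put $h_k=h(\Sigma_k|\mathbf V)$. Since $h_{L+1}-h_1\le D+\frac12\ln(L+1)$, there is $k\le L$ with $h_{k+1}-h_k\le(D+\ln(L+1))/L$. Let $\nu$ be the random probability measure whose density is the squared modulus of the unitary Fourier transform of $\sqrt{f_k}$. The increment $h_{k+1}-h_k$ is the expected relative entropy of $f_k(\cdot-W_{k+1})$ with respect to $f_{k+1}$. Therefore
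\[
h_{k+1}-h_k\ge\EE\big\lVert\sqrt{f_k}(\cdot-W_{k+1})-\sqrt{f_{k+1}}\big\rVert_{L^2}^2\ge\EE\int\gamma(t)\,\nu(dt).
\]
For the last step, replace $\sqrt{f_{k+1}}$ by the conditional mean of $\sqrt{f_k}(\cdot-W_{k+1})$ given $\mathbf V$. Then use Plancherel's theorem and the independence of $V_{k+1}$ and $f_k$. By \eqref{eq:char}, for $|x|\le1$,
\[
\EE\big\lVert\sqrt{f_k}(\cdot+x)-\sqrt{f_k}\big\rVert_{L^2}^2\le4\,\EE\int\min(t^2,1)\nu(dt)\le Ce^{2D}\frac{D+\ln(L+1)}L .
\]
Taking $L=\lceil C(1+D)e^{2D}\rceil$ with $C$ large, we get $\EE\norm{f_k(\cdot+x)-f_k}_{L^1}\le\frac1{64}$ for all $|x|\le1$.

Now condition also on the interval $[a,a+1)$, $a\in\mathbb Z$, which contains $\Sigma_k$. The expected $L^1$ distance between the conditional density and the uniform density on this interval is at most $\int_{-1}^1\EE\norm{f_k(\cdot+x)-f_k}_{L^1}dx\le\frac1{32}$. With probability at least $\frac12$ the distance is at most $\frac1{16}$. In that case the conditional density is at least $\frac12$ outside a subset of the interval of measure at most $\frac18$. The convolution of two such densities is at least $\frac1{16}$ on an interval of length one. This gives the required representation for a sum of $2k$ copies of $X$. Take $\ell=2L$ and absorb the other copies into $N$.
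\end{proof}

\begin{lemma}\label{lem:regularize}
Let $\ell$ be as above and let $r\ge1$ be an integer. There is $t\in(0,1]$ such that the normalized sums $\tilde S_n$ of $\tilde X=(X+\sqrt tZ)/\sqrt{1+t}$ satisfy $J(\tilde S_r)\preceq C\ell\,\Id$ and
\[
\Ent(S_n\|G)\le\Ent(\tilde S_n\|G)+Cd(1+D)e^{-cr/\ell}\qquad\text{for all }n\ge2r.
\]
\end{lemma}

\begin{proof}
A sum of $j\ge3$ independent uniform variables on $[0,1]$ has Fisher information at most $C/j$, by Lemma \ref{lem:moments} and Stam's inequality. Fix a unit vector $\theta$ and $a\ge1$. Apply Lemma \ref{lem:uniform} to $\lfloor a/\ell\rfloor$ groups of terms in $X^{(1)}+\dots+X^{(a)}$, and condition on everything except the uniform variables. By Chernoff's bound, outside an event of probability at most $Ce^{-c_0a/\ell}$, the sum is conditionally a constant plus $\zeta\theta$, where the scalar $\zeta$ satisfies $J(\zeta)\le C\ell/a$. Here $c_0>0$ is universal.

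Set $t=e^{-c_0r/\ell}/\ell$, and first take $a=r$. Integrate by parts in $Z$ on the exceptional event and in $\zeta$ off it. This gives
\[
\inner\theta{J(S_r+\sqrt tZ)\theta}\le C\ell+Ce^{-c_0r/\ell}/t\le C\ell,
\]
which proves the first claim.

Next, add the noise one coordinate at a time and use the data processing inequality. With $\theta_1,\dots,\theta_d$ the standard basis,
\[
\Ent(S_n\|G)-\Ent(\tilde S_n\|G)\le h(S_n+\sqrt tZ)-h(S_n)\le\sum_{j=1}^dI(Z_j;S_n+\sqrt tZ_j\theta_j).
\]
To bound the $j$-th term, use the above conditioning with $\theta=\theta_j$ and $a=n-1$. It is independent of $Z_j$, so it can only increase the mutual information. Off the exceptional event, the conditional information is at most $I(Z_j;\zeta+\sqrt{nt}Z_j)\le\frac12ntJ(\zeta)\le C\ell t$. On that event it is at most
\[
I(Z_j;X^{(n)}+\sqrt{nt}Z_j\theta_j)\le D+\tfrac12\ln(1+nt).
\]
The $j$-th term is thus at most $C\ell t+Ce^{-c_0n/\ell}(D+\ln(1+n/\ell))\le C(1+D)e^{-c_0r/\ell}$.
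\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ent}]
Note that $\EE\norm X^4\ge d^2$. For $n<20$, use $\Ent(S_n\|G)\le\Ent(X\|G)\le dD$. For $n\ge20$, take $r=\lfloor n/20\rfloor$ in Lemma \ref{lem:regularize} and apply Theorem \ref{thm:fisher} to $\tilde X$. Since $\EE\norm{\tilde X}^4\le C\EE\norm X^4$ and $e^{-cr/\ell}\le C\ell/n$,
\[
\Ent(S_n\|G)\le\frac{C\ell\,\EE\norm X^4}n+\frac{Cd(1+D)\ell}n\le C(1+D)^2e^{2D}\frac{\EE\norm X^4}n.\qedhere
\]
\end{proof}

\section{Exact convergence rates}

We now work under the assumptions of Theorem \ref{thm:exact}. Set
\[
\tau=\sqrt{n_*/n},\qquad\delta=\big(\EE\norm X^{2m}\big)^{\frac1{2m-2}}/\sqrt n .
\]
Then $K\ge1$, $K^{m/(m-1)}\delta^2\le\tau^2$ and $\tau\le m^{-C_0}$. The constant $C_0$ is taken sufficiently large, and the constants $C$ below do not depend on it. We will compare $\Fi(Y_s\|G)$ with
\[
\cF(s):=\sum_{k=3}^m\frac{\norm{\kappa_k(Y_s)}^2}{(k-1)!},\qquad\text{for which}\quad\cF(1)=\cF_m,\quad\int_0^1\cF(s)\frac{ds}{2s}=\cE_m .
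\]

\subsection{The lower bound}

This part uses only the moments of $X$. We begin by showing that the cumulants are small as operators, even when their Hilbert--Schmidt norms are large.

\begin{lemma}\label{lem:cumulant}
Let $T,T'$ be tensors of orders $a,a'\in\{1,\dots,m\}$, and let $k=a+a'$. Then
\[
|\inner{\kappa_k(Y_s)}{T\otimes T'}|\le(16m^3\delta)^{k-2}\norm T\norm{T'}.
\]
\end{lemma}

\begin{proof}
We may assume that $k\ge3$ and $s=1$. Let $\xi=X/\sqrt n$, so that $n\EE\norm\xi^{2m}=\delta^{2m-2}$. Since $n\delta^2\ge1$, we have $\EE\norm\xi^{2j}\le\delta^{2j}$ for $j\le m$. Let $T\xi$ denote contraction in the first index, so that $n\EE\norm{T\xi}^2=\norm T^2$. Splitting according to whether $\norm\xi\le\delta$ gives
\[
n\EE\big[\norm{T\xi}^2\norm\xi^{2j}\big]\le2\delta^{2j}\norm T^2,\qquad0\le j<m .
\]
Hence, for independent copies $\xi^1,\xi^2,\dots$ and any indices $l_1,\dots,l_a$, not necessarily distinct,
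\[
n\EE\inner T{\xi^{l_1}\otimes\dots\otimes\xi^{l_a}}^2\le2\delta^{2a-2}\norm T^2 .
\]
By the moment--cumulant formula, $\kappa_k(\xi)$ is a combination of tensors $\EE[\xi^{l_1}\otimes\dots\otimes\xi^{l_k}]$, with coefficients whose absolute values sum to at most $k^k$. Since $\kappa_k(S_n)=n\kappa_k(\xi)$, the Cauchy--Schwarz inequality gives the bound $2k^k\delta^{k-2}\norm T\norm{T'}$. Finally, $2k^k\le(2k^3)^{k-2}\le(16m^3)^{k-2}$.
\end{proof}

Let $\psi$ be the cumulant series of $Y_s$. The Appell tensors $A_k$ of $Y_s$ are the symmetric tensors defined by
\[
e^{\inner zx-\psi(z)}=\sum_k\frac{\inner{A_k(x)}{z^{\otimes k}}}{k!}.
\]

\begin{lemma}\label{lem:appell}
For symmetric tensors $T_k$ of order $k$,
\[
\EE\Big(\sum_{k=1}^m\inner{T_k}{A_k(Y_s)}\Big)^2\le(1+m^C\tau)\sum_{k=1}^mk!\,\norm{T_k}^2 .
\]
\end{lemma}

\begin{proof}
The generating series of $\EE[A_k(Y_s)\otimes A_l(Y_s)]$ is $\exp(\psi(z+w)-\psi(z)-\psi(w))$. Thus
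\[
\EE\big[\inner{T_k}{A_k(Y_s)}\inner{T_l}{A_l(Y_s)}\big]=\sum_\pi\Big\langle T_k\otimes T_l,\bigotimes_{V\in\pi}\kappa_{|V|}(Y_s)\Big\rangle,
\]
where $\pi$ ranges over the partitions of the $k+l$ indices in which every part meets both the first $k$ and the last $l$. Suppose that $\pi$ has $j$ parts, and put $u=k+l-2j$. The partitions with $u=0$ contribute $k!\norm{T_k}^2$ if $k=l$, and there are none otherwise. Operator norms multiply under tensor products, so by Lemma \ref{lem:cumulant} any partition contributes at most $(16m^3\delta)^u\norm{T_k}\norm{T_l}$ in absolute value. Choosing one index from each side in each part, we see that the number of partitions with $j$ parts is at most
\[
\binom kj\binom ljj!\,j^u\le m^{2u}\sqrt{k!\,l!}.
\]
Summing over $u\ge1$ and then over $k,l\le m$ proves the lemma.
\end{proof}

The generating series also gives $\EE[Y_s\otimes A_k(Y_s)]=\kappa_{k+1}(Y_s)$ and $\EE[\nabla A_k(Y_s)]=0$ for $k\ge2$. Consider the vector field $F=\sum_{k=2}^{m-1}\kappa_{k+1}(Y_s)A_k/k!$. If $\Fi(Y_s\|G)$ is finite, integration by parts yields
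\[
\EE\inner{Y_s-\rho(Y_s)}{F(Y_s)}=\cF(s).
\]
Lemma \ref{lem:appell}, applied to each coordinate, gives $\EE\norm{F(Y_s)}^2\le(1+m^C\tau)\cF(s)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:lower}
\Fi(Y_s\|G)\ge(1-m^C\tau)\,\cF(s),\qquad0\le s\le1 .
\end{equation}

\subsection{The upper bound}

In this subsection we assume condition (a). The first task is to remove $K$ from the leading term.

\begin{lemma}\label{lem:bootstrap}
For every $n\ge Cm^9n_*$ we have $J(S_n)\preceq(1+Cm^9n_*/n)\Id$.
\end{lemma}

\begin{proof}
Let $M(x)=\sup_{n\ge x}\norm{J(S_n)}_{op}$. Fix $x_0$ such that $\vartheta:=C_1m^7n_*/x_0\le\frac18$, where $C_1$ is a large constant. By \eqref{eq:block}, $M(x_0)\le2K$.

Let $x\ge x_0$, $n\ge4x$ and $2\le k<m$. Apply \eqref{eq:product} to $S_n$, with two blocks of size $\lceil n/4\rceil$ and $k-2$ blocks of size $\lfloor n/(10m)\rfloor$. Their Fisher matrices are bounded by $4M(x)\Id$ and $40mK\Id$ respectively. Hence, for every $k$-tensor $T$,
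\[
\big(\EE\inner T{\rho_k(S_n)}^2\big)^{1/2}\le4M(x)(40mK)^{\frac{k-2}2}\norm T .
\]
Lemma \ref{lem:cumulant}, whose proof is valid for every $n$, shows that the contraction of $\kappa_{k+1}(S_n)$ with a unit vector $\theta$ has norm at most $(16m^3\delta)^{k-1}$. Our choice of $x_0$ ensures that $16m^3\delta\sqrt{40mK}\le1$. So \eqref{eq:iid} gives
\[
\big(\EE\inner\theta{S_n-\rho(S_n)}^2\big)^{1/2}\le64m^3\delta M(x)+(Cm\tau)^{m-1}.
\]
The square of the left side is $\inner\theta{J(S_n)\theta}-1$. Therefore
\begin{equation}\label{eq:recursion}
M(4x)\le1+\vartheta+\vartheta K^{-\frac m{m-1}}M(x)^2,\qquad x\ge x_0 .
\end{equation}
Put $M_j=M(4^jx_0)$ and $\lambda=2\vartheta K^{-m/(m-1)}$. The sequence $M_j$ is non-increasing, $M_{j+1}\le\max(4,\lambda M_j^2)$, and $\lambda M_0\le\frac12K^{-1/(m-1)}$. If $M_j>4$, iteration gives $M_j\le M_0(\lambda M_0)^{2^j-1}$. When $2^j\ge m$ the right side is at most $1$, a contradiction. Thus $M(4m^2x_0)\le4$, and \eqref{eq:recursion} gives $M(16m^2x_0)\le1+17\vartheta$. For $n$ as in the statement, take $x_0=n/(16m^2)$.
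\end{proof}

We can now prove the counterpart of Lemma \ref{lem:appell} for the scores.

\begin{lemma}\label{lem:scores}
For symmetric tensors $T_k$ of order $k$,
\[
\EE\Big(\sum_{k=1}^m\inner{T_k}{\rho_k(Y_s)}\Big)^2\le(1+m^C\tau)\sum_{k=1}^mk!\,\norm{T_k}^2 .
\]
\end{lemma}

\begin{proof}
Take $L=\lceil1/\tau\rceil$ disjoint blocks $N_1,\dots,N_L$ of size $a=\lfloor n/L\rfloor\ge n_*/(4\tau)$. By Lemma \ref{lem:bootstrap}, $J(S_a)\preceq(1+m^C\tau)\Id$. The first inequality in \eqref{eq:block}, used with $a$ in place of $r$, then gives $J(N_j)\preceq L\Lambda\,\Id$ for some $1\le\Lambda\le1+m^C\tau$.

By \eqref{eq:product}, the sum in the lemma is the conditional expectation, given $Y_s$, of
\[
\sum_{k=1}^m\binom Lk^{-1}\sum_{j_1<\dots<j_k}\inner{T_k}{\rho(N_{j_1})\otimes\dots\otimes\rho(N_{j_k})}.
\]
The scores $\rho(N_j)$ are independent and centered, so all these terms are orthogonal. The second moment is thus at most $\sum_k\binom Lk^{-1}(L\Lambda)^k\norm{T_k}^2$. It remains to note that
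\[
\binom Lk^{-1}(L\Lambda)^k\le k!\,\Lambda^m(1-m/L)^{-m}\le k!\,(1+m^C\tau).\qedhere
\]
\end{proof}

Apply Lemma \ref{lem:scores} to each coordinate of the sum in \eqref{eq:iid}. The triangle inequality gives
\[
\sqrt{\Fi(Y_s\|G)}\le\sqrt{(1+m^C\tau)\cF(s)}+\sqrt s\,(Cm\tau)^{m-1}.
\]
Squaring, and using $(x+y)^2\le(1+\tau)x^2+2y^2/\tau$, we arrive at
\begin{equation}\label{eq:upper}
\Fi(Y_s\|G)\le(1+m^C\tau)\,\cF(s)+s\,(m^C\tau)^{2m-3}.
\end{equation}

\subsection{Proofs of Theorems \ref{thm:exact} and \ref{thm:criterion}}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
In case (a), the estimate for Fisher information is \eqref{eq:lower} and \eqref{eq:upper} at $s=1$. Integrating these inequalities by \eqref{eq:debruijn} gives \eqref{eq:exact}.

In case (b), the lower bound still follows from \eqref{eq:lower}. For the upper bound, apply Lemma \ref{lem:regularize} with $\tilde r=\lceil Cm\ell\ln n\rceil$, where $C$ is chosen so that $e^{-c\tilde r/\ell}\le n^{-3m}$. Then $\tilde X$ satisfies (a) with parameters $\tilde r$ and $C\ell$. Since $\EE\norm{\tilde X}^{2m}\le(Cm)^m\EE\norm X^{2m}$, its value of $n_*$ is at most $m^Cn_*$. In particular $n\ge2\tilde r$. The cumulants of $\tilde X$ are no larger in norm than those of $X$, and $d(1+D)\le n_*\le n$. Integrating \eqref{eq:upper} for $\tilde X$, we get
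\[
\Ent(S_n\|G)\le(1+m^C\tau)\cE_m+(m^C\tau)^{2m-3}+Cn^{1-3m}.
\]
As $\tau\ge n^{-1/2}$, this proves \eqref{eq:exact}.

The upper bound on $\cW_2$ is Talagrand's inequality. For the lower bound, take an optimal coupling of $S_n$ and $G$ and add Gaussian noise to both. Joint convexity of relative entropy gives $\Ent(Y_{1/2}\|G)\le\frac12\cW_2^2(S_n,G)$. On the other hand, \eqref{eq:debruijn} and \eqref{eq:lower} give $\Ent(Y_{1/2}\|G)\ge2^{-m-1}\cE_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
In case (b) of Theorem \ref{thm:exact} we have $n_*\le d^{o(1)}\ln n+d^{\frac m{m-1}+o(1)}=o(n)$, so $\varepsilon\to0$. Hence (i), (iii) and (iv) are equivalent. By Pinsker's inequality, (i) implies (ii).

Suppose that (iv) fails, and let $k\ge3$ be the first index for which $\norm{\kappa_k(S_n)}\not\to0$. Pass to a subsequence on which this norm is bounded below. Let $T=\kappa_k(S_n)/\norm{\kappa_k(S_n)}$ and $Q=\inner T{A_k}$, where $A_k$ is the Appell tensor of $S_n$. Then $\EE Q(S_n)=0$, and $Q(S_n)$ has bounded variance by Lemma \ref{lem:appell}.

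Write the generating series of $A_k$ as $e^{\inner zx-\norm z^2/2}\cdot e^{\norm z^2/2-\psi(z)}$. The first factor generates the Hermite tensors $H_j$. In the second, the derivatives at $0$ of orders $1,\dots,k-1$ tend to zero in norm, and the derivative of order $k$ is $-\kappa_k(S_n)+o(1)$. Consequently,
\[
Q(G)=\inner T{H_k(G)}-\norm{\kappa_k(S_n)}+o(1)\qquad\text{in }L^2 .
\]
So $Q(S_n)$ and $Q(G)$ have bounded variances, and their means stay apart. If (ii) held, they could be coupled to agree on an event of probability tending to one. Conditioning on this event changes each mean by $o(1)$, which is a contradiction.
\end{proof}

\subsection{The case of tensor powers: proof of Theorem \ref{thm:tensor}}

Here constants may depend on $q$ and $\alpha$. Write $X=\Phi(g)$, which is isotropic in dimension $d=\binom pq$. Let $r=\lceil p^{q+\alpha/2}\rceil$. We first show that $J(S_r)\preceq C\Id$ for large $p$, using three known results.
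\begin{itemize}
\item (Carbery--Wright \cite{CW}.) A polynomial $Q$ of degree $k$ with $\EE Q(g)^2=1$ satisfies $\PP(|Q(g)|\le t)\le C_kt^{1/k}$.
\item (Mourtada \cite[Theorem 4]{Mourtada}.) Let $V$ be isotropic in $\RR^{d'}$, with $\PP(|\inner\theta V|\le t)\le(C_1t)^\gamma$ for all unit $\theta$ and $t>0$, where $0<\gamma\le1$. For $r\ge6d'/\gamma$ independent copies and $0<t<1$, one has $\PP\big(\lambda_{\min}(\frac1r\sum_iV_i^{\otimes2})\le t\big)\le(C_2t)^{\gamma r/6}$, with $C_2$ depending only on $C_1$ and $\gamma$.
\item (Matrix Rosenthal inequality \cite[Theorem A.1]{CGT}.) Independent positive semi-definite $d\times d$ matrices $P_i$, with $d\ge3$, satisfy $\EE\norm{\sum_iP_i}_{op}^2\le C\norm{\sum_i\EE P_i}_{op}^2+C\ln^2(d)\,\EE\max_i\norm{P_i}_{op}^2$.
\end{itemize}

View $S_r$ as a function of the Gaussian vector $(g^{(1)},\dots,g^{(r)})$. Let $A$ be its Jacobian matrix, and set
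\[
M=AA^T=\sum_{a=1}^p\frac1r\sum_{i=1}^r\partial_a\Phi(g^{(i)})^{\otimes2},\qquad\lambda=\lambda_{\min}(M).
\]
The vector $\partial_a\Phi(g)$ is isotropic in the span of the coordinates whose index set contains $a$, and the projections onto these spans add up to $q\Id$. The first two results and a union bound over $a$ give $\PP(\lambda\le t)\le p(Ct)^{cr}$ for $0<t<1$. Thus each fixed moment of $1/\lambda$ is bounded for large $p$.

Fix a unit vector $\theta$, and let $w=M^{-1}\theta$ and $v=A^Tw$. Since $Av=\theta$, the score $\inner\theta{\rho(S_r)}$ is the conditional expectation of the Gaussian divergence of $v$. Therefore
\[
\inner\theta{J(S_r)\theta}\le\EE\norm v^2+\EE\norm{\nabla v}^2 .
\]
We have $\norm v^2\le1/\lambda$, and for each partial derivative,
\[
\partial v=(\mathrm I-A^TM^{-1}A)(\partial A)^Tw-A^TM^{-1}(\partial A)v .
\]
The first matrix on the right is an orthogonal projection, and $\norm{A^TM^{-1}}_{op}^2=1/\lambda$. With $P_i=\frac1r\sum_{a,a'}\partial_a\partial_{a'}\Phi(g^{(i)})^{\otimes2}$, it follows that
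\[
\norm{\nabla v}^2\le2\lambda^{-2}\Big(\Big\lVert\sum_iP_i\Big\rVert_{op}+\max_i\Tr P_i\Big).
\]
Now $\sum_i\EE P_i=q(q-1)\Id$, and $\Tr P_i$ has $L^k$ norm at most $C_kd/r$ for every $k$. Taking $k$ large shows that $\max_i\Tr P_i$ has $L^2$ norm at most $Cp^{-\alpha/4}$. The matrix Rosenthal inequality and Cauchy--Schwarz give $\EE\norm{\nabla v}^2\le C$. Hence $J(S_r)\preceq C\Id$.

Since $\EE\norm X^{2m}\le C_md^m$, for a sufficiently large fixed $m$ we have $n_*\le Cp^{q+\alpha/2}$. Then $\varepsilon\le Cn^{-\alpha/(4(q+\alpha))}$, and increasing $m$ we may assume that $\varepsilon^{2m-3}=o(n^{-2})$. By Theorem \ref{thm:exact}, it only remains to evaluate $\cE_m$.

The entries of $\kappa_k(X)$ are indexed by $k$-tuples of $q$-element sets, and are bounded by a constant depending on $k$ and $q$. By sign symmetry, an entry vanishes unless every element belongs to an even number of the sets. Hence $\norm{\kappa_k(X)}^2\le C_kp^{qk/2}$. The resulting bounds on successive terms of $\cE_m$ decrease by a factor of order $p^{q/2}/n=o(1)$.

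If $q$ is even, the non-zero entries of $\kappa_3(X)$ equal $1$. They correspond to the triples $(E_1\cup E_2,E_2\cup E_3,E_3\cup E_1)$, with $E_1,E_2,E_3$ disjoint sets of size $q/2$. So $\norm{\kappa_3(X)}^2\sim p^{3q/2}/((q/2)!)^3$, and the term $k=3$ dominates.

If $q$ is odd, then $\kappa_3(X)=0$. For disjoint sets $E_1,\dots,E_4$ of sizes $1,q-1,1,q-1$, the entry of $\kappa_4(X)$ indexed by $(E_1\cup E_2,E_2\cup E_3,E_3\cup E_4,E_4\cup E_1)$ equals $1$. So $\norm{\kappa_4(X)}^2\asymp p^{2q}$, and the term $k=4$ dominates.\qed

\end{document}
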